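\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\at}{\mathbin{@}}

\title{Residually finite $p$-groups without coarse embeddings into Hilbert space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every prime $p$, we construct a finitely generated residually finite
$p$-group $G$ which does not coarsely embed into a Hilbert space.
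In particular, a residually finite torsion group need not be exact.
The group $G$ acts on a rooted tree and is generated by
two finite elementary abelian subgroups.
Its definition uses only $3\times3$ matrices over truncated polynomial rings,
and no small cancellation theory is involved.
The obstruction is a spectral estimate on finite spaces of
colored tree automorphisms.
As a consequence, we obtain a finitely generated torsion branch group
with no coarse embedding into a Hilbert space.
\end{abstract}

\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

This paper concerns the large scale geometry of
finitely generated residually finite torsion groups.
The first infinite groups of this kind are
the $p$-groups of E. S. Golod \cite{Go},
which solved the general Burnside problem.
R. I. Grigorchuk \cite{Gri} and N. Gupta and S. Sidki \cite{GS}
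later found explicit examples acting on rooted trees.
These examples are amenable (see \cite{BKN}).
On the other hand, M. Ershov \cite{E} proved that
an infinite residually finite torsion group can have property (T),
and hence can be non-amenable.
It is then natural to ask whether such groups always retain
one of the standard weak forms of amenability,
namely exactness or coarse embeddability into a Hilbert space.
Property (T) does not decide this question,
since all linear groups are exact (\cite{GHW}).

Exactness of a finitely generated group is equivalent to property A
(\cite{Oz}).
G. Yu \cite{Yu} showed that property A implies
coarse embeddability into a Hilbert space,
and that the latter implies the coarse Baum--Connes conjecture.
The first groups without such an embedding are due to M. Gromov \cite{Gro},
who placed expanders in Cayley graphs by graphical small cancellation
(see also \cite{AD,Os20}).
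G. Arzhantseva and R. Tessera \cite{AT} obtained further examples,
in which the obstruction is a relative Poincar\'e inequality.
Two earlier results come closest to our question.
D. Osajda \cite{Os18} constructed residually finite non-exact groups,
answering \cite[Problem 10.4.6]{BO}.
His groups have elements of infinite order,
and their non-exactness is detected by graphs of large girth with walls
rather than by an obstruction to coarse embedding.
R. Coulon and D. Gruber \cite[Theorem 2.13]{CG} constructed
torsion groups with no coarse embedding into a Hilbert space.
Their groups have finite exponent,
so by E. Zelmanov's theorem \cite{Z} they are not residually finite.
As far as we know, it has remained open whether
a finitely generated residually finite torsion group can even fail to be exact.

We answer both forms of the question.
For every prime $p$ we define a group $G$ of automorphisms of a rooted tree
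with the following properties.
\begin{itemize}
\item $G$ is residually finite and is generated by
two finite elementary abelian $p$-groups (Definition \ref{defG}).
\item The order of every element of $G$ is a power of $p$
(Theorem \ref{torsion}).
\item $G$ does not coarsely embed into a Hilbert space (Theorem \ref{main}).
Hence $G$ does not have property A and
its reduced $C^*$-algebra is not exact (Corollary \ref{nonexact}).
\item $G$ is contained in a finitely generated torsion branch group,
which has no coarse embedding into a Hilbert space either
(Corollary \ref{branch}).
\end{itemize}

In Section 3 we prove two lemmas on finite groups.
The first one gives a spectral gap for a group generated by
three abelian subgroups (Lemma \ref{three}).
It is a case of the method of J. Dymara and T. Januszkiewicz \cite{DJ},
in the form developed by M. Ershov and A. Jaikin-Zapirain \cite{EJ}.
The second one produces large direct powers inside such groups
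(Lemma \ref{independent}).

In Section 4 we define $G$.
It is generated by a finite group acting at the root and by
three commuting finite groups $b_1(L),b_2(L),b_3(L)$
which are directed along one ray.
We refer to $1,2,3$ as colors.
The root group together with any single color generates a finite group,
and the same is true at every level of the tree (Lemma \ref{finite}).
The proof that $G$ is a $p$-group follows the usual pattern
for directed groups (\cite{Gri,GS,BGS}).

Section 5 contains the proof of non-embeddability.
We color the vertices of a deep level at random,
and we permit a directed generator only when
its color agrees with that of the vertex lying on the ray.
Each deep vertex then receives a single color,
and so the permitted moves stay in a finite set.
Near the root, however, all three colors are available,
and Lemma \ref{three} applies.
We use this to average an almost invariant function
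over larger and larger finite groups, one level at a time.
The main point is that the total loss of norm is bounded
independently of the number of levels (Proposition \ref{norm}).

We close the introduction with some comments on related work.
Passing an almost invariant object from one level of a tree to the next
is a familiar way of proving amenability.
It underlies the `M\"unchhausen trick' of V. A. Kaimanovich \cite{Ka}
and the results of \cite{BKN,Br09,Br14} on directed groups.
J. Brieussel \cite{Br09} showed that
directed groups on trees of bounded valency are amenable and that
amenability can fail for unbounded valency.
Our tree has rapidly growing valency,
and we use the passage between levels to obtain an obstruction.
As in \cite{AT}, this obstruction controls
displacement along certain finite subgroups only.
Apart from Schoenberg's theorem and standard linear algebra,
the proofs of Theorem \ref{torsion} and Theorem \ref{main} are self-contained.

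%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}

We write $\#A$ for the number of elements of a finite set $A$.
Our convention for commutators is $[g,h]=ghg^{-1}h^{-1}$.
By a $p$-group we mean a group in which
the order of every element is a power of $p$.

If a finite group $\Gamma$ acts unitarily on a Hilbert space, then
\[
P_\Gamma=\frac1{\#\Gamma}\sum_{g\in\Gamma}g
\]
is the orthogonal projection onto the invariant vectors.
It commutes with every unitary which normalizes $\Gamma$.
For a subgroup $\Gamma'\subset\Gamma$ one has $1-P_{\Gamma'}\leq1-P_\Gamma$.
We also use the inequality $1-P_1\cdots P_m\leq\sum_i(1-P_i)$,
valid for commuting projections $P_i$.

Let $G$ be a group with a finite generating set $\Sigma$.
We equip $G$ with the word metric $d(g,h)=\lvert gh^{-1}\rvert$.
A map $f$ from $G$ to a Hilbert space is a coarse embedding
if there are non-decreasing functions $\rho_-,\rho_+$ on $[0,\infty)$,
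tending to infinity, such that
\[
\rho_-(d(g,h))\leq\lVert f(g)-f(h)\rVert\leq\rho_+(d(g,h))
\quad\forall g,h\in G.
\]
The existence of such a map does not depend on $\Sigma$,
and it passes to finitely generated subgroups.
The following consequence is standard.

\begin{lemma}\label{kernel}
Suppose that $G$ coarsely embeds into a Hilbert space,
and let $\Omega$ be a group containing $G$.
For every $\delta>0$, there exist
unit vectors $(u_w)_{w\in\Omega}$ in a real Hilbert space and
a finite set $\Phi\subset G$ with the following properties.
\begin{enumerate}
\item $\lVert u_{sw}-u_w\rVert\leq\delta$ for all $s\in\Sigma$ and $w\in\Omega$.
\item $\langle u_w,u_{w'}\rangle\leq1/4$ whenever $ww'^{-1}\notin\Phi$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $f$ be a coarse embedding and let $t>0$.
By Schoenberg's theorem \cite{Sch},
there are unit vectors $(u_g)_{g\in G}$ such that
$\langle u_g,u_h\rangle=\exp(-t\lVert f(g)-f(h)\rVert^2)$.
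For small $t$, they satisfy (1) on $G$.
They satisfy (2) on $G$ when $\Phi$ is a large ball.
Now choose representatives $\tau$ for the cosets $G\tau\subset\Omega$
and put $u_{g\tau}=u_g\otimes e_\tau$,
where the vectors $e_\tau$ are orthonormal.
\end{proof}

Let $X_1,X_2,\dots$ be finite groups.
For $k\geq0$, let $T_k$ be the rooted tree whose vertices are
the words $x_{k+1}x_{k+2}\dots x_{k+m}$ with $m\geq0$ and $x_j\in X_j$.
We put $T=T_0$.
The vertices of $T$ of length $k$ form its $k$-th level,
and the subtree below such a vertex is identified with $T_k$.
We denote by $v_k$ the vertex of level $k$
all of whose letters are identity elements.
The group $X_{k+1}$ is regarded as a subgroup of $\Aut(T_k)$,
acting on the first letter by left multiplication.

For $g\in\Aut(T)$ and a vertex $v$ of level $k$,
the section $g|_v\in\Aut(T_k)$ is defined by $g(vw)=g(v)\,g|_v(w)$.
Thus $(gh)|_v=g|_{h(v)}\,h|_v$.
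Sections of elements of $\Aut(T_k)$ are defined in the same way.
For $g\in\Aut(T_k)$ and a vertex $v$ of level $k$,
we let $g\at v\in\Aut(T)$ be the automorphism
which acts as $g$ below $v$ and fixes all other vertices.
Every subgroup of $\Aut(T)$ is residually finite,
because the levels of $T$ are finite.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Two lemmas on finite groups}

From now on we fix a prime $p$.
Let $\F$ be the field with $q=p^3$ elements and let $L=\F^3$,
regarded as an additive group.
The index $c$ always ranges over $\{1,2,3\}$, and $c+1$ is read modulo $3$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{A spectral gap}

The next lemma is known (\cite{DJ,EJ}).
We give a short proof,
using an inequality for two projections which appears in \cite{FNW}.

\begin{lemma}\label{three}
Let $\Gamma$ be a finite group generated by
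the images of three homomorphisms $y_c:L\to\Gamma$.
Suppose that for each $c$ there is
a homomorphism $z_c:L\otimes_\F L\to\Gamma$,
whose image commutes with $y_c(L)$ and $y_{c+1}(L)$, such that
\[
[y_c(\lambda),y_{c+1}(\mu)]=z_c(\lambda\otimes\mu)
\quad\forall\lambda,\mu\in L.
\]
Then, in every finite dimensional unitary representation of $\Gamma$,
\[
1-P_\Gamma\leq4\sum_{c=1}^3(1-P_{y_c(L)}).
\]
\end{lemma}
\begin{proof}
Put $P_c=P_{y_c(L)}$ and $R_c=1-P_c$.
We claim that
\begin{equation}\label{anticomm}
R_cR_{c+1}+R_{c+1}R_c\geq-q^{-1/2}(R_c+R_{c+1}).
\end{equation}
We may restrict to the subspace on which
$L\otimes_\F L$ acts, through $z_c$, by a character $\psi$.
If $\psi$ is trivial, then $R_c$ and $R_{c+1}$ commute
and \eqref{anticomm} is clear.
Otherwise
\[
L_\psi=\{\mu\in L\mid\psi(\lambda\otimes\mu)=1\quad\forall\lambda\in L\}
\]
is a proper $\F$-subspace of $L$.
For all $\lambda,\mu\in L$ we have
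\[
P_c\,y_{c+1}(\mu)P_c=P_c\,y_c(\lambda)y_{c+1}(\mu)P_c
=\psi(\lambda\otimes\mu)P_c\,y_{c+1}(\mu)P_c,
\]
so this operator vanishes unless $\mu\in L_\psi$.
Averaging over $\mu$ gives $\lVert P_cP_{c+1}P_c\rVert\leq1/q$.
The space is an orthogonal sum of subspaces of dimension one or two
which are irreducible under the pair $P_c,P_{c+1}$.
On a summand of dimension one, the left-hand side of \eqref{anticomm}
is non-negative.
On a summand of dimension two,
$R=R_c+R_{c+1}$ has eigenvalues $1\pm\theta$ with $0\leq\theta\leq q^{-1/2}$,
and the left-hand side equals $R^2-R\geq-\theta R$.
This proves the claim.

Let $\Delta=R_1+R_2+R_3$.
Summing \eqref{anticomm} over $c$ and using $q\geq8$, we get
\[
\Delta^2\geq(1-2q^{-1/2})\Delta\geq\Delta/4.
\]
So every non-zero eigenvalue of $\Delta$ is at least $1/4$.
The kernel of $\Delta$ is the range of $P_\Gamma$, and the lemma follows.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
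\subsection{Congruence subgroups}

For $h\in\N$, let $R(h)=\F[t]/(t^{3h})$ and define
\begin{align*}
X(h)&=\{g\in\SL_3(R(h))\mid g\equiv1\bmod t\},\\
A(h)&=\{g\in\SL_3(R(h))\mid g\equiv1\bmod t^{2h}\}.
\end{align*}
Then $X(h)$ is a finite $p$-group and $A(h)$ is a normal subgroup of it.
The map $M\mapsto1+M$ identifies $A(h)$ with the additive group of
matrices of trace zero with entries in $t^{2h}R(h)$.
Thus $A(h)$ is a vector space of dimension $24h$ over $\F_p$.

Let $E_{ij}$ be the matrix units and
write $e_{ij}(a)=1+aE_{ij}$ for $i\neq j$.
We have $[e_{il}(a),e_{lj}(a')]=e_{ij}(aa')$ for distinct $i,l,j$.
We abbreviate
\[
x_1=e_{12},\quad x_2=e_{23},\quad x_3=e_{31}.
\]
For $\lambda=(\lambda_1,\lambda_2,\lambda_3)\in L$ and $m\in\N$, put
\[
\lambda[m]=\lambda_1t+\lambda_2t^2+\lambda_3t^{m+1}\in tR(h).
\]
The map $\lambda\mapsto x_c(\lambda[m])$ is a homomorphism from $L$ to $X(h)$.

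\begin{lemma}\label{independent}
Let $N\in\N$ and $h\geq N^2+4$.
Let $\Lambda\subset X(h)^N$ be the subgroup generated by the elements
\[
\bigl(x_c(\lambda[1]),\dots,x_c(\lambda[N])\bigr),
\quad c\in\{1,2,3\},\ \lambda\in L.
\]
Then $[\Lambda,\Lambda]$ contains $A(h)^N$.
\end{lemma}
\begin{proof}
Regard $X(h)^N$ as a subgroup of $\SL_3(\RR)$,
where $\RR$ is the $\F[t]$-algebra $R(h)^N$.
Let $s=(t,t^2,\dots,t^N)\in\RR$.
Then $\Lambda$ is generated by the groups $x_c(V_1)$,
where $V_1$ is the $\F$-span of $t,t^2,ts$.
The span of the products of $r$ elements of $V_1$ is
\[
V_r=\operatorname{span}_\F\{t^{r+a}s^b\mid a,b\geq0,\ a+b\leq r\}.
\]

We claim that $e_{ij}(V_r)\subset\Lambda$ whenever $r\equiv j-i\bmod3$,
and that this group lies in $[\Lambda,\Lambda]$ if $r\geq2$.
The case $r=1$ is the definition.
Let $r\geq2$, let $l$ be the third index,
and let $r'\in\{1,2\}$ be congruent to $j-l$.
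Then $r-r'$ is positive and congruent to $l-i$.
The group $e_{ij}(V_r)$ is generated by the commutators of
$e_{il}(V_{r-r'})$ with $e_{lj}(V_{r'})$, so the claim follows by induction.

Let $i\neq j$, $n\geq N+4$ and $0\leq b<N$.
Choose $r\in\{n-2,n-1,n\}$ congruent to $j-i$.
Since $(n-r)+b\leq N+1\leq r$, we have $t^ns^b\in V_r$.
Hence $[\Lambda,\Lambda]$ contains $e_{ij}(t^{N+4}f(s))$
for every polynomial $f$ of degree less than $N$ over $\F[t]$.
For $1\leq m\leq N$, the element $\prod_{m'\neq m}(s-t^{m'})$,
where $m'$ runs over $\{1,\dots,N\}\setminus\{m\}$,
vanishes in all coordinates except the $m$-th.
Its $m$-th coordinate is a unit times $t^e$ for some $e\leq N^2$.
As $2h-2\geq N^2+N+4$, it follows that
\[
e_{ij}(t^{2h-2}\RR)\subset[\Lambda,\Lambda]\quad\text{for all }i\neq j.
\]

It remains to obtain the diagonal matrices.
Since $2(2h-2)\geq3h$, we have $(1+M)(1+M')=1+M+M'$
when $M$ and $M'$ have entries in $t^{2h-2}\RR$.
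The matrix $e_{21}(t^2)$ lies in $\Lambda$, and for $a\in t^{2h-2}\RR$,
\[
e_{21}(t^2)\,e_{12}(a)\,e_{21}(t^2)^{-1}
=1+aE_{12}+at^2(E_{22}-E_{11})-at^4E_{21}.
\]
Therefore $1+at^2(E_{22}-E_{11})$ belongs to $[\Lambda,\Lambda]$.
Conjugating $e_{23}(a)$ by $e_{32}(t^2)$,
we get $1+at^2(E_{33}-E_{22})$ in the same way.
These matrices and the groups $e_{ij}(t^{2h}\RR)$ generate $A(h)^N$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A directed $p$-group}

In this section we define the group $G$ and
establish its algebraic properties.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{The construction}

Set $\delta=1/(300p)$.
For each $k\geq1$, fix a power $N_k$ of $p$ with $N_k\geq4^k\delta^{-2}$.
Then
\begin{equation}\label{sums}
\sum_{k\geq1}N_k^{-1/2}\leq\delta\quad\text{and}\quad
\sum_{k\geq1}N_k^{-1}\leq\delta^2.
\end{equation}
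We are going to choose integers $h_1,h_2,\dots$ inductively.
We write
\[
X_k=X(h_k),\quad A_k=A(h_k),\quad U_{k,c}=x_c(tR(h_k))\subset X_k
\]
and
\[
\Sigma_k=\{x_c(\lambda[m])\mid c\in\{1,2,3\},\ \lambda\in L,\ 1\leq m\leq N_k\}
\subset X_{k+1}.
\]
Note that $1\in\Sigma_k$.
Put $r_k=k\cdot\#X_k$, and let $\Sigma_k^{r_k}$ be
the set of products of $r_k$ elements of $\Sigma_k$.
Define $J_1=\emptyset$ and
\[
J_{k+1}=A_{k+1}\cap\bigcup_{u,\pi,u'\in\Sigma_k^{r_k}}u\langle\pi\rangle u'^{-1}.
\]

\begin{lemma}\label{choice}
There exist integers $h_k$ and subgroups $F_k\subset W_k\subset A_k$
such that the following hold for every $k\geq1$.
\begin{enumerate}
\item $h_{k+1}\geq N_k^2+4$.
\item $W_k$ has index $p^2$ in $A_k$, and
it contains $J_k$ and the three groups $A_k\cap U_{k,c}$.
\item $F_k$ has index $N_k$ in $W_k$, and $\#F_k\geq N_k$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $h_1,\dots,h_{k-1}$ have been chosen.
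A set of the form $u\langle\pi\rangle u'^{-1}$ is
a left coset of a cyclic subgroup of $X_k$.
A cyclic subgroup meets $A_k$ in at most $p$ elements,
and so does each of its cosets.
Hence, for $k\geq2$,
\[
\#J_k\leq p\,(3q^3N_{k-1})^{3r_{k-1}},
\]
and this bound does not depend on $h_k$.
The groups $A_k\cap U_{k,c}$ span a subspace of dimension $9h_k$
of the $24h_k$-dimensional $\F_p$-space $A_k$.
So for all large $h_k$ there is a subgroup $W_k$ as in (2).
Taking $h_k$ still larger, we can arrange
$\#W_k\geq N_k^2$ and, if $k\geq2$, $h_k\geq N_{k-1}^2+4$.
Any subgroup $F_k\subset W_k$ of index $N_k$ then satisfies (3).
\end{proof}

We fix these data and consider the trees $T_k$
associated with $X_1,X_2,\dots$.
Since $p^2\geq4$, we can choose $a_{k,1},a_{k,2},a_{k,3}\in A_k$
so that the four cosets $W_k$ and $a_{k,c}W_k$ are distinct.
Choose also a map $\iota_k:W_k\to\{1,\dots,N_k\}$
whose fibers are the cosets of $F_k$.
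For $k\geq1$ and $\lambda\in L$, we define $b_{k-1,c}(\lambda)\in\Aut(T_{k-1})$
recursively as the automorphism which fixes every letter $x\in X_k$
and has the sections
\begin{equation}\label{recursion}
b_{k-1,c}(\lambda)|_x=
\begin{cases}
b_{k,c}(\lambda)&x=1\\
x_c(\lambda[\iota_k(\omega)])&x=a_{k,c}\omega,\ \omega\in W_k\\
1&\text{otherwise.}
\end{cases}
\end{equation}
We write $b_c=b_{0,c}$.
Unwinding the recursion, we get
\begin{equation}\label{product}
b_c(\lambda)=\prod_{k\geq1}\ \prod_{\omega\in W_k}
x_c(\lambda[\iota_k(\omega)])\at(v_{k-1}a_{k,c}\omega).
\end{equation}
Here $v_{k-1}a_{k,c}\omega$ is the vertex obtained
by appending the letter $a_{k,c}\omega$ to $v_{k-1}$.
The subtrees below these vertices are pairwise disjoint
as $k$, $c$ and $\omega$ vary.
It follows that each $b_c$ is a homomorphism and that
the three images commute.
The same holds for the maps $b_{k,c}$.
Let $B_k\subset\Aut(T_k)$ be the group generated by
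$b_{k,1}(L)$, $b_{k,2}(L)$ and $b_{k,3}(L)$.
It is a finite elementary abelian $p$-group.

\begin{definition}\label{defG}
We let $G$ be the subgroup of $\Aut(T)$ generated by $A_1$ and $B_0$.
\end{definition}

Being a subgroup of $\Aut(T)$, the group $G$ is residually finite.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Torsion}

For $b\in B_{k-1}$ and $x\in X_k$, formula \eqref{recursion} shows that
$b|_x$ is in $B_k$ if $x=1$ and is in $\Sigma_k$ if $x\neq1$.
In the latter case $b|_x$ is trivial unless $x\in A_k\setminus W_k$.

\begin{theorem}\label{torsion}
The group $G$ is a $p$-group.
\end{theorem}
\begin{proof}
First, let $g\in\Aut(T_{k-1})$ be a product of
elements of $X_k$ and at most $n$ elements of $B_{k-1}$.
It acts on the first letter as left multiplication by some $\pi\in X_k$.
Let $\ell$ be the order of $\pi$, which is a power of $p$.
Then $g^\ell$ fixes every letter $x\in X_k$,
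and it has $p$-power order as soon as all the sections $g^\ell|_x$ do.
Fix one of the factors of $g$ taken from $B_{k-1}$.
It occurs $\ell$ times in $g^\ell$, and in the computation of $g^\ell|_x$
we take its sections at the letters $u\pi^jx$ for $0\leq j<\ell$,
with a fixed $u\in X_k$.
These letters are distinct, so at most one of them equals $1$.
Consequently $g^\ell|_x$ is a product of at most $n\cdot\#X_k$ elements of
$\Sigma_k\cup B_k$, at most $n$ of which are taken from $B_k$.

Any element of $G$ is a product of elements of $X_1$ and
at most $n$ elements of $B_0$, for some $n\geq1$.
We apply the reduction above for $k=1,2,\dots,n$ in turn.
It remains to show that a product $g\in\Aut(T_n)$ of at most $r_n$ elements of
$\Sigma_n\cup B_n$ has $p$-power order.

Let $\pi\in\Sigma_n^{r_n}$ be the element by which $g$ acts on the first letter,
and let $\ell$ be its order.
Take $x\in X_{n+1}$ and follow its images as the factors of $g^\ell$
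are applied one by one.
These images have the form $u\pi^jx$ with $u\in\Sigma_n^{r_n}$.
If none of them equals $1$, then $g^\ell|_x$ is
a product of elements of $\Sigma_{n+1}$ and lies in $X_{n+2}$.
Suppose that one of them, say $u'\pi^{j'}x$, equals $1$.
Then all of them have the form $u\pi^{j-j'}u'^{-1}$.
Those which lie in $A_{n+1}$ therefore lie in $J_{n+1}\subset W_{n+1}$.
So the factors from $B_n$ contribute only elements of $B_{n+1}$,
and $g^\ell|_x\in B_{n+1}$.
In both cases $g^\ell|_x$ has $p$-power order.
\end{proof}

The next lemma says that a single color generates only a finite group.

\begin{lemma}\label{finite}
For every $n\geq0$ and every $c$, the subgroup $H_{n,c}\subset\Aut(T_n)$
generated by $X_{n+1}$ and $b_{n,c}(L)$ is finite.
\end{lemma}
\begin{proof}
Put $U=U_{n+2,c}$, and let $H'\subset\Aut(T_{n+1})$ be the group
generated by $U$ and $b_{n+1,c}(L)$.
All sections of elements of $H_{n,c}$ at letters of $X_{n+1}$ lie in $H'$.
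So it is enough to see that $H'$ is finite.

The subset $U\subset X_{n+2}$ and its complement are invariant under $H'$.
By Lemma \ref{choice} (2), $U$ does not meet $A_{n+2}\setminus W_{n+2}$.
Hence the sections of the generators of $H'$ at letters in $U$
lie in $b_{n+2,c}(L)$.
Their sections at letters outside $U$ lie in $X_{n+3}$.
By invariance, the same two statements hold for all elements of $H'$.
Since $b_{n+2,c}(L)$ and $X_{n+3}$ are finite, so is $H'$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Non-embeddability}

We keep the notation of Section 4.
In Sections 5.1 and 5.2 an integer $n\geq2$ is fixed,
and the vertices of level $n$ are called leaves.
None of the constants will depend on $n$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Colored automorphisms}

A coloring is a map $\chi$ from the set of leaves to $\{1,2,3\}$.
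Let $S$ be the set of pairs $(\chi,w)$,
where $\chi$ is a coloring and $w\in\Aut(T)$ satisfies
\[
w|_{w^{-1}(v)}\in H_{n,\chi(v)}\quad\text{for every leaf }v.
\]
By Lemma \ref{finite}, $S$ is finite.
We make $S$ a probability space by choosing $\chi$ uniformly
and then choosing $w$ uniformly among the automorphisms allowed by $\chi$.
In particular, the colors of the leaves are independent and uniform.
The mass of $(\chi,w)$ is proportional to $\prod_v(\#H_{n,\chi(v)})^{-1}$.

Call $g\in\Aut(T)$ admissible for $\chi$
if $g|_v\in H_{n,\chi(v)}$ for every leaf $v$.
In this case
\begin{equation}\label{move}
g\cdot(\chi,w)=(\chi\circ g^{-1},gw)
\end{equation}
is a point of $S$ with the same mass as $(\chi,w)$.
If $g'$ is admissible for $\chi\circ g^{-1}$,
then $g'g$ is admissible for $\chi$
and $g'\cdot(g\cdot(\chi,w))=(g'g)\cdot(\chi,w)$.
We use two kinds of admissible elements.

First, the automorphisms whose sections at all leaves are trivial
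form a finite group.
They are admissible for every coloring, so this group acts on $S$.

Second, the section of $b_c(\lambda)$ at $v_n$ is $b_{n,c}(\lambda)$,
and its sections at all other leaves lie in $X_{n+1}$.
Thus $b_c(\lambda)$ is admissible for $\chi$ whenever $\chi(v_n)=c$.
As it fixes $v_n$, the formula
\[
\lambda\cdot(\chi,w)=b_{\chi(v_n)}(\lambda)\cdot(\chi,w)
\]
defines a measure preserving action of $L$ on $S$.

Let $E$ be a finite dimensional complex Hilbert space
and let $\HH=L^2(S;E)$.
Both actions give unitary representations on $\HH$.
For $\xi\in\HH$, we put
\[
e(\xi)=\lVert(1-P_L)\xi\rVert\quad\text{and}\quad
\lVert\xi\rVert_\infty=\max_{s\in S}\lVert\xi(s)\rVert.
\]
Note that $e$ is a seminorm with $e(\xi)\leq\lVert\xi\rVert$,
and that averaging over a group does not increase $\lVert\cdot\rVert_\infty$.

Next we introduce the groups over which we will average.
Let $1\leq k\leq n-1$.
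For a coset $Y\in A_k/F_k$, viewed as a set of letters, define
\[
A_{k+1}[Y]=\Bigl\{\,\prod_{x\in Y}a\at(v_{k-1}x)\Bigm|a\in A_{k+1}\Bigr\}.
\]
These groups have disjoint supports. We set
\[
K_k=\prod_{Y\in A_k/F_k}A_{k+1}[Y]\quad\text{and}\quad
K_k'=\prod_{Y\neq F_k}A_{k+1}[Y].
\]
Finally, let $M_1=A_1$ and $M_{k+1}=A_{k+1}[F_k]\subset K_k$.
All these groups have trivial sections at the leaves, so they act on $S$.

For $a\in A_k$, let $\hat a$ be the corresponding element of $M_k$.
Below $v_{k-1}$ it acts by multiplying the $k$-th letter by $a$.
If $k\geq2$, it also acts below the vertices $v_{k-2}x$
with $x\in F_{k-1}\setminus\{1\}$.
The elements $b_c(\lambda)$ are trivial there, because $F_{k-1}\subset W_{k-1}$.
We have $\hat a\,A_{k+1}[Y]\,\hat a^{-1}=A_{k+1}[aY]$,
and in particular $M_k$ normalizes $K_k$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Averaging level by level}

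Let $C=2592p^2$.
The following lemma is the place where the three colors are combined.

\begin{lemma}\label{gap}
Let $1\leq k\leq n-1$.
If $\zeta\in\HH$ is $M_k$-invariant and $\lVert\zeta\rVert_\infty\leq2$, then
\[
\lVert(1-P_{K_k})\zeta\rVert^2\leq C\bigl(e(\zeta)^2+N_k^{-1}\bigr).
\]
\end{lemma}
\begin{proof}
Let $K$ be the product of the groups $A_{k+1}[Y]$ with $Y\subset W_k$.
We first estimate $\lVert(1-P_K)\zeta\rVert$.

For $z\in A_k$, let $\ell_z=\hat z(v_n)$.
This leaf has $z$ as its $k$-th letter and $1$ as all other letters.
Conjugating the action of $L$ on $S$ by $\hat z$,
we obtain an action in which $\lambda$ moves $(\chi,w)$
by $\hat z\,b_c(\lambda)\,\hat z^{-1}$, where $c=\chi(\ell_z)$.
Let $\Pi_z=\hat zP_L\hat z^{-1}$ be the associated projection.
Since $\zeta$ is $M_k$-invariant,
\begin{equation}\label{conjugate}
\lVert(1-\Pi_z)\zeta\rVert=e(\zeta).
\end{equation}

Put $Z_c=a_{k,c}^{-1}F_k$.
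The sets $W_k,Z_1,Z_2,Z_3$ are pairwise disjoint.
Fix $\mathbf z=(z_1,z_2,z_3)\in Z_1\times Z_2\times Z_3$ and define
\[
y_c(\lambda)=\hat z_c\,b_c(\lambda)\,\hat z_c^{-1}\in\Aut(T).
\]
Since $z_ca_{k,c}\in F_k$ and $\iota_k$ is constant on cosets of $F_k$,
it follows from \eqref{recursion} and \eqref{product} that
$y_c(\lambda)=u_c(\lambda)\,\bar x_c(\lambda)$, where
\[
\bar x_c(\lambda)=\prod_{\omega\in W_k}
x_c(\lambda[\iota_k(\omega)])\at(v_{k-1}\omega)
\]
and
\[
u_c(\lambda)=\bigl(b_{k,c}(\lambda)\at(v_{k-1}z_c)\bigr)
\prod_{j<k}\ \prod_{\omega\in W_j}
x_c(\lambda[\iota_j(\omega)])\at(v_{j-1}a_{j,c}\omega).
\]
The supports of $u_1(L)$, $u_2(L)$ and $u_3(L)$ are disjoint from one another
and from the supports of all the $\bar x_c(L)$.
Hence the groups $u_c(L)$ generate a finite abelian group
commuting with the group $\Lambda$ generated by the $\bar x_c(L)$.

Let $\Gamma$ be the finite group generated by $y_1(L),y_2(L),y_3(L)$.
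We have
\[
[y_c(\lambda),y_{c+1}(\mu)]=[\bar x_c(\lambda),\bar x_{c+1}(\mu)].
\]
Below $v_{k-1}\omega$, this commutator acts as
$e_{13}$, $e_{21}$ or $e_{32}$, for $c=1,2,3$ respectively,
evaluated at $\lambda[m]\mu[m]$ with $m=\iota_k(\omega)$.
This expression is $\F$-bilinear in $(\lambda,\mu)$, and
the commutator commutes with $y_c(L)$ and $y_{c+1}(L)$.
So $\Gamma$ satisfies the hypothesis of Lemma \ref{three}.
Moreover, $\Lambda$ is a copy of the group of Lemma \ref{independent}
with $N=N_k$ and $h=h_{k+1}$, and $K$ corresponds to $A(h)^N$.
Therefore
\[
K\subset[\Lambda,\Lambda]=[\Gamma,\Gamma]\subset\Gamma.
\]

Now consider the event
\[
S_{\mathbf z}=\{(\chi,w)\in S\mid\chi(\ell_{z_c})=c\text{ for }c=1,2,3\}.
\]
Each $y_c(\lambda)$ is admissible on $S_{\mathbf z}$ and
fixes the three leaves $\ell_{z_1},\ell_{z_2},\ell_{z_3}$.
Thus $\Gamma$ acts on $S_{\mathbf z}$ by \eqref{move}, preserving the measure.
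On $L^2(S_{\mathbf z};E)$, the projection $P_{y_c(L)}$ is
the restriction of $\Pi_{z_c}$.
By Lemma \ref{three} and \eqref{conjugate}, we obtain
\[
\int_{S_{\mathbf z}}\lVert((1-P_K)\zeta)(s)\rVert^2\,ds
\leq4\sum_{c=1}^3\lVert(1-\Pi_{z_c})\zeta\rVert^2=12\,e(\zeta)^2.
\]
The integrand does not depend on $\mathbf z$.
Averaging over $\mathbf z$ yields
\begin{equation}\label{weighted}
\int_S\varphi_1(s)\varphi_2(s)\varphi_3(s)\,
\lVert((1-P_K)\zeta)(s)\rVert^2\,ds\leq12\,e(\zeta)^2,
\end{equation}
where $\varphi_c(\chi,w)$ is the proportion of $z\in Z_c$ with $\chi(\ell_z)=c$.
The function $\varphi_c$ has mean $1/3$ and variance $2/(9\,\#F_k)$.
By Chebyshev's inequality,
the set where $\varphi_c<1/6$ has measure at most $8/\#F_k\leq8/N_k$.
Hence $\varphi_1\varphi_2\varphi_3\geq6^{-3}$
outside a set of measure at most $24/N_k$.
Since $\lVert(1-P_K)\zeta\rVert_\infty\leq4$, \eqref{weighted} gives
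\[
\lVert(1-P_K)\zeta\rVert^2\leq2592\,e(\zeta)^2+384/N_k.
\]

The group $K_k$ is the direct product of $p^2$ conjugates of $K$ under $M_k$,
one for each coset of $W_k$ in $A_k$.
As $\zeta$ is $M_k$-invariant, we conclude
\[
\lVert(1-P_{K_k})\zeta\rVert^2\leq p^2\lVert(1-P_K)\zeta\rVert^2
\leq C\bigl(e(\zeta)^2+N_k^{-1}\bigr).\qedhere
\]
\end{proof}

The next lemma shows that $e^2$ splits almost additively
under the projection $P_{K_k}$.
It is essential that the coefficient of $e(\xi)$ is exactly one.

\begin{lemma}\label{split}
Let $1\leq k\leq n-1$.
If $\xi\in\HH$ is $M_k$-invariant and $\lVert\xi\rVert\leq1$, then
\[
\bigl(e(P_{K_k}\xi)^2+e((1-P_{K_k})\xi)^2\bigr)^{1/2}
\leq e(\xi)+(2/N_k)^{1/2}.
\]
\end{lemma}
\begin{proof}
Write $P=P_{K_k}$ and $P'=P_{K_k'}$.
We first show that $P'$ commutes with $P_L$.
The group $K_k'$ fixes $v_n$,
so it preserves each of the sets $\{(\chi,w)\in S\mid\chi(v_n)=c\}$.
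On this set $L$ acts through $b_c$.
For a coset $Y\neq F_k$ in $A_k$, the automorphism $b_c(\lambda)$ fixes
the vertices $v_{k-1}x$ with $x\in Y$ and
has the same section at all of them.
This section lies in $X_{k+1}$, which normalizes $A_{k+1}$.
Hence $b_c(\lambda)$ normalizes $K_k'$, and $P'$ commutes with $P_L$.
It follows that
\begin{equation}\label{pythagoras}
e(P'\xi)^2+e((1-P')\xi)^2=e(\xi)^2.
\end{equation}

For $Y\in A_k/F_k$, let $P_Y$ be the projection associated with $A_{k+1}[Y]$
and put
\[
\eta_Y=(1-P_Y)\prod_{Y'\neq Y}P_{Y'}\,\xi.
\]
The vectors $\eta_Y$ are the images of $\xi$
under mutually orthogonal projections.
The group $M_k$ fixes $\xi$ and permutes these projections transitively,
so all $\eta_Y$ have the same norm.
There are at least $N_k$ cosets $Y$.
Thus $\eta=\eta_{F_k}=P'\xi-P\xi$ satisfies $\lVert\eta\rVert^2\leq1/N_k$.
Since
\[
P\xi=P'\xi-\eta\quad\text{and}\quad(1-P)\xi=(1-P')\xi+\eta,
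\]
the lemma follows from \eqref{pythagoras} and
the triangle inequality in $\HH\oplus\HH$.
\end{proof}

\begin{proposition}\label{norm}
Suppose that $\xi\in\HH$ takes values in the unit sphere of $E$ and satisfies
$\lVert(1-P_{A_1})\xi\rVert\leq\delta$ and $e(\xi)\leq\delta$.
Then
\[
\lVert P_{K_{n-1}}\cdots P_{K_2}P_{K_1}P_{A_1}\xi\rVert^2\geq1/2.
\]
\end{proposition}
\begin{proof}
Put $\xi_0=P_{A_1}\xi$.
Then $\lVert\xi_0\rVert^2\geq1-\delta^2$ and $e(\xi_0)\leq2\delta$.
For $1\leq k\leq n-1$, let
\[
\xi_k=P_{K_k}\xi_{k-1}\quad\text{and}\quad\zeta_k=\xi_{k-1}-\xi_k.
\]
We have $\lVert\xi_k\rVert_\infty\leq1$ and $\lVert\zeta_k\rVert_\infty\leq2$.
The vector $\xi_{k-1}$ is $M_k$-invariant,
because $M_1=A_1$ and $M_k\subset K_{k-1}$ for $k\geq2$.
As $M_k$ normalizes $K_k$, the vector $\zeta_k$ is $M_k$-invariant, too.

Define
\[
\sigma_k=\Bigl(e(\xi_k)^2+\sum_{j=1}^ke(\zeta_j)^2\Bigr)^{1/2}.
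\]
Lemma \ref{split} and the triangle inequality in the plane give
$\sigma_k\leq\sigma_{k-1}+(2/N_k)^{1/2}$.
By \eqref{sums}, we get $\sigma_{n-1}\leq(2+\sqrt2)\delta$, and hence
\[
\sum_{k=1}^{n-1}e(\zeta_k)^2\leq12\delta^2.
\]
Since $P_{K_k}\zeta_k=0$, Lemma \ref{gap} and \eqref{sums} imply
\[
\sum_{k=1}^{n-1}\lVert\zeta_k\rVert^2\leq13C\delta^2.
\]
Finally, $\xi_k$ is orthogonal to $\zeta_k$, and so
\[
\lVert\xi_{n-1}\rVert^2
=\lVert\xi_0\rVert^2-\sum_{k=1}^{n-1}\lVert\zeta_k\rVert^2
\geq1-(1+13C)\delta^2.
\]
With $C=2592p^2$ and $\delta=1/(300p)$,
the right-hand side is greater than $1/2$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{The main theorem}

\begin{theorem}\label{main}
For every prime $p$, the finitely generated residually finite $p$-group $G$
does not coarsely embed into a Hilbert space.
\end{theorem}
\begin{proof}
Assume that it does.
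Apply Lemma \ref{kernel} with $\Sigma=A_1\cup B_0$, $\Omega=\Aut(T)$
and $\delta=1/(300p)$.
We obtain unit vectors $u_w$ and a finite set $\Phi$.

Let $n\geq2$ and form the space $S$ of Section 5.1.
Let $E$ be the complexified span of the finitely many vectors $u_w$
with $(\chi,w)\in S$, and define $\xi\in\HH$ by $\xi(\chi,w)=u_w$.
Every element of $A_1$ or $L$ changes $w$
by left multiplication with an element of $\Sigma$.
Hence Lemma \ref{kernel} (1) shows that
$\xi$ satisfies the hypotheses of Proposition \ref{norm}.
Therefore $\xi'=P_{K_{n-1}}\cdots P_{K_1}P_{A_1}\xi$ satisfies
$\lVert\xi'\rVert^2\geq1/2$.

Let $g=g_0g_1\cdots g_{n-1}$, where $g_0\in A_1$ and $g_k\in K_k$
are independent and uniformly distributed.
Then $\xi'(\chi,w)$ is the expectation of $u_{gw}$.
By conditioning on $g_0,\dots,g_{n-2}$, we see that
$g$ takes any given value with probability at most $1/\#K_{n-1}$.
So, if $g'$ is an independent copy of $g$,
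the probability that $gg'^{-1}\in\Phi$ is at most $\#\Phi/\#K_{n-1}$.
From Lemma \ref{kernel} (2), we get
\[
\lVert\xi'(\chi,w)\rVert^2=\mathbb E\,\langle u_{gw},u_{g'w}\rangle
\leq\frac14+\frac{\#\Phi}{\#K_{n-1}}
\]
for every $(\chi,w)\in S$.
The set $\Phi$ does not depend on $n$, while $\#K_{n-1}\geq2^{N_{n-1}}$.
For large $n$ this contradicts $\lVert\xi'\rVert^2\geq1/2$.
\end{proof}

\begin{corollary}\label{nonexact}
For every prime $p$, there exists a finitely generated residually finite
$p$-group which does not have property A and
whose reduced $C^*$-algebra is not exact.
\end{corollary}
\begin{proof}
A finitely generated group with exact reduced $C^*$-algebra has property A
by \cite{Oz}, and a group with property A coarsely embeds into a Hilbert space
by \cite{Yu}.
So $G$ is such a group.
\end{proof}

\begin{corollary}\label{branch}
There exists a finitely generated torsion branch group
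which does not coarsely embed into a Hilbert space.
\end{corollary}
\begin{proof}
S. Kionke and E. Schesler \cite[Theorem 1.1]{KS} proved that
every finitely generated residually finite torsion group embeds
in a finitely generated torsion branch group.
Apply this to $G$, and recall that coarse embeddability
passes to finitely generated subgroups.
\end{proof}

\begin{remark}
The proof of Proposition \ref{norm} adds up the squares of
the losses at the various levels,
and for this it relies on orthogonality.
It does not tell us whether $G$ coarsely embeds
into $\ell^r$ for some $r>2$, or into another uniformly convex Banach space.
We also do not claim that the Cayley graph of $G$ contains
a weakly embedded expander.
\end{remark}

\end{document}
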